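\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Lem}[subsubsection]{Lemma}
\newtheorem{Prop}[subsubsection]{Proposition}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Roman{mainThm}}
\newtheorem{mainCor}[mainThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[subsubsection]{Example}
\newtheorem{Rem}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\ad}{\mathrm{ad}}

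\title[Nef cones of Shimura varieties modulo $p$]{Nef cones and Seshadri constants of Shimura varieties modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the nef and the ample automorphic line bundles on the flag space of every compact Shimura variety of Hodge type modulo an odd prime of hyperspecial level. This extends the ample cone conjecture of Tian--Xiao, and theorems of Yang in type $A$, to all groups of Hodge type. We also compute the exact Seshadri constant along the superspecial locus for Siegel, orthogonal and inert unitary Shimura varieties with one noncompact factor. Both results come from a convex function on a Bruhat--Tits building which Frobenius multiplies by $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
In characteristic zero, a curvature computation decides whether an automorphic bundle is positive. After reduction modulo $p$ the answer changes and depends on $p$. For instance, Moret-Bailly \cite{MB} found families of abelian surfaces over $\PP^1$ with Hodge bundle $\mathcal O(p)\oplus\mathcal O(-1)$. It is therefore a basic problem to find the automorphic line bundles that are ample in characteristic $p$.

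Andreatta--Goren \cite{AG} solved this problem for Hilbert modular surfaces at inert primes. Tian--Xiao \cite{TX} found necessary conditions for Hilbert and quaternionic Shimura varieties, and conjectured that they are sufficient. Yang proved their conjecture \cite{YangI}, and went on to treat flag spaces of unitary Shimura varieties \cite{YangII}. For other groups there are sufficient conditions, due to Brunebarbe--Goldring--Koskivirta--Stroh and Alexandre, see \cite{Ale}.

Here we solve the problem for all compact Shimura varieties of Hodge type. The method also applies after blowing up the superspecial points, where it gives exact Seshadri constants.

\subsection{The nef cone}\label{sub:IntroNef}
Let $p$ be an odd prime and let $k=\overline{\mathbb F}_p$, with Frobenius $\sigma$. Fix a Shimura datum $(\mathsf G,\mathsf X)$ of Hodge type, a reductive model $\cG$ of $\mathsf G$ over $\mathbb Z_p$, and a sufficiently small level $K^p\cG(\mathbb Z_p)$. Let $S$ be the geometric special fiber, at a place above $p$, of the integral canonical model \cite{KisI}, and put $G=\cG_k$.

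The de Rham $G$-torsor $\cH$ on $S$ has a reduction $\cH_P$ to a parabolic subgroup $P$, given by the Hodge filtration. Choose a maximal torus and a Borel subgroup $T\subset B\subset P$. The \emph{flag space} is $Y=\cH_P/B$, and each $\lambda\in X^*(T)_\Q$ defines a $\Q$-line bundle $\cL(\lambda)$ on $Y$. We call the roots of $B$ \emph{negative}, so that dominant weights give nef line bundles on $G/B$. A simple root is \emph{compact} if it is a root of the Levi factor of $P$.

\subsubsection{} Write $G^{\ad}=\prod_c G_c$ as a product of simple groups. These are permuted by $\sigma$. We call $c$ \emph{noncompact} if the image $P_c$ of $P$ in $G_c$ is a proper subgroup, and \emph{compact} otherwise.

Let $\widetilde\Delta$ be the set of nodes of the extended Dynkin diagram, and let $\alpha_i$ be the root of the node $i$. The extra node of the factor $c$ is written $0_c$, so that $\alpha_{0_c}=-\theta_c$ for the highest root $\theta_c$. A noncompact factor has exactly one simple root that is not compact, and we write $\eta_c$ for its node. This root is long, and it has coefficient one in $\theta_c$.

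The group $\pi_1(G^{\ad})$ acts on $\widetilde\Delta$. Let $\tau$ be the element that sends $\eta_c$ to $0_c$ for noncompact $c$ and is trivial on the compact factors. Put $\gamma=\sigma\circ\tau$. Thus
\begin{equation}\label{eq:gamma}
\gamma(\eta_c)=0_{\sigma c}\quad(c\text{ noncompact}),\qquad \gamma(0_c)=0_{\sigma c}\quad(c\text{ compact}).
\end{equation}

\subsubsection{} We call a noncompact factor $c$ \emph{exceptional} if no other factor in its $\sigma$-orbit is noncompact, and $0_c$ is joined to $\eta_c$ by an edge. The second condition says that $G_c=\mathrm{PGL}_n$ and $G_c/P_c\simeq\PP^{n-1}$. Let $f$ be the size of the $\sigma$-orbit. An exceptional factor is of one of two kinds.
\begin{itemize}
\item It is \emph{split} if $\sigma^f$ acts trivially on its Dynkin diagram. Then $\gamma^f$ rotates its extended diagram by one step.
\item Otherwise it is \emph{unitary}. Then $n\ge3$, and $\gamma^f$ exchanges $0_c$ and $\eta_c$.
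\end{itemize}
For exceptional $c$, let $\ell_c+1$ be the size of the $\gamma$-orbit of $0_c$, which is $nf$ or $2f$ respectively. For any other noncompact $c$, let $\ell_c$ be the least $\ell\ge1$ such that $\sigma^{-\ell}c$ is noncompact. We call the nodes $\gamma^{-j}(0_c)$ with $0\le j\le\ell_c$ the \emph{chain} of $c$, and we set
\[
I_c(\lambda)=\sum_{j=0}^{\ell_c}p^{-j}\,\big\langle\lambda,\alpha^\vee_{\gamma^{-j}(0_c)}\big\rangle .
\]

\begin{mainThm}\label{Thm:Nef}
Suppose that $S$ is proper. Then $\cL(\lambda)$ is nef on $Y$ if and only if
\begin{enumerate}[$(a)$]
\item $\langle\lambda,\alpha^\vee\rangle\ge0$ for every compact simple root $\alpha$, and
\item $I_c(\lambda)\ge0$ for every noncompact factor $c$.
\end{enumerate}
It is ample if and only if all of these inequalities are strict.

If $S$ is not proper, then $(a)$ and $(b)$ still imply that $\cL(\lambda)$ has nonnegative degree on every complete curve in $Y$. The converse holds if there is no split exceptional factor.
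\end{mainThm}

\begin{Example}
In classical coordinates the inequalities read as follows.
\begin{enumerate}
\item For Hilbert modular varieties with $p$ inert and weight $(k_c)_c$, they are the inequalities $pk_c\ge k_{\sigma^{-1}c}$ of Tian--Xiao.
\item For $\mathrm{GSp}_{2g}$ with $g\ge2$, they are $k_1\ge\dots\ge k_g$ and $pk_g\ge k_1$.
\item For $\mathrm{GSpin}(n,2)$ with $n\ge3$, scalar weight $w$ and dominant $\mathrm{SO}_n$-weight $(\lambda_1,\lambda_2,\dots)$, condition $(b)$ is $(p-1)w\ge(p+1)\lambda_1$.
\end{enumerate}
\end{Example}

\begin{Rem}
In type $A$, Theorem \ref{Thm:Nef} overlaps with \cite{YangI,YangII}. Those proofs proceed by induction over strata, using Hasse invariants and descriptions of strata in terms of other Shimura varieties. Our proof is independent of them. We know of no earlier determination of the cone in types $B$, $C$ and $D$ outside their low rank coincidences with type $A$.
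\end{Rem}

\begin{Rem}
For noncompact $S$, all our statements concern complete curves in the interior. We do not treat curves that meet the boundary of a compactification.
\end{Rem}

\subsection{Seshadri constants}\label{sub:IntroSeshadri}
Now assume that $\dim S\ge2$ and that there is exactly one noncompact factor $c$. Let $f$ be the size of its $\sigma$-orbit and put $q=p^f$. Assume also that $\gamma^f$ exchanges $0_c$ and $\eta_c$. Equivalently, $\sigma^f$ and the opposition involution have the same effect on $\eta_c$. This holds in types $B$, $C$ and $D^{\R}$, and for unitary groups of any signature at inert primes.

Under these assumptions the Hodge filtration can be compared with the conjugate filtration. The two agree on a finite set $\Sigma\subset S$, the \emph{superspecial locus}, see Section \ref{sub:Superspecial}. Let $\widetilde Y$ be the pullback of $Y$ to the blow-up of $S$ along $\Sigma$, with exceptional divisor $E$. Let $\varpi$ be the fundamental weight of $\eta_c$. Then $\cL(-\varpi)$ descends to a $\Q$-line bundle $\omega$ on $S$. Put
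\[
\kappa=\begin{cases}q^2+1&\text{if $c$ is not exceptional,}\\ q^2-q+1&\text{if $c$ is exceptional.}\end{cases}
\]

\begin{mainThm}\label{Thm:Seshadri}
For $t\in\Q$, the class $\cL(\lambda)-tE$ has nonnegative degree on every complete curve in $\widetilde Y$ if and only if $\lambda$ satisfies $(a)$ and $0\le\kappa t\le qI_c(\lambda)$. In particular,
\[
\inf_{C}\ \frac{\deg_C\omega}{\sum_{s\in\Sigma}\operatorname{mult}_sC}=\frac{q-1}{\kappa},
\]
where $C$ runs over the complete integral curves in $S$ that meet $\Sigma$. The infimum is attained.
\end{mainThm}

\begin{mainCor}\label{Cor:Abelian}
Let $A$ be a principally polarized abelian scheme of relative dimension $g\ge2$ over a smooth projective connected curve over $k$, with Hodge bundle $\omega_A$. If some fiber is not superspecial, then the number of superspecial fibers is at most
\[
\frac{p^2+1}{p-1}\,\deg\omega_A .
\]
\end{mainCor}

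Equality holds for a Moret-Bailly family multiplied by a constant superspecial abelian variety.

\subsection{The proofs of Theorems \ref{Thm:Nef} and \ref{Thm:Seshadri}}
Take a complete curve in $Y$. We study all lattices in the isocrystal at its geometric generic point simultaneously.

\smallskip
\textbf{Step 1:} Each alcove of the Bruhat--Tits building extends over a finite cover of the curve, and so it has a vector-valued degree. These degrees are the gradients of a convex function $h$ on the building.

\smallskip
\textbf{Step 2:} Frobenius acts by an isometry $\Phi$, and $h\circ\Phi=ph$. A negative value of $h$ would force exponential decrease along a $\Phi$-orbit, whereas convexity allows only linear decrease. Hence $h\ge0$.

\smallskip
\textbf{Step 3:} The degree of $\cL(\lambda)$ is a linear combination of the values of $h$ at the vertices of one alcove. This proves that $(a)$ and $(b)$ are sufficient. For necessity we construct curves on which only the vertices of a single chain move.

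\smallskip
\textbf{Step 4:} The Hodge and conjugate filtrations are two vertices $x$ and $y$. We show that they can meet at most $h(x)+h(y)$ times, as in Liouville's inequality. With a correction in the exceptional case, this bound is attained on the curves of Step 3.

\begin{Rem}
Several ingredients have precedents. Convexity of degrees of Borel reductions goes back to Behrend \cite{Beh}, and degree functions on buildings are studied by Cornut \cite{Cor}. On Dieudonn\'e lattices, $h$ is a function field analogue of the Faltings height, whose variation in an isogeny class is studied by Kisin--Mocz \cite{KM}. The rational curves of Step 3 generalize those of Moret-Bailly \cite{MB}, Helm \cite{Hel} and Tian--Xiao \cite{TX}. The remaining curves are one-dimensional flag strata in the sense of \cite{EvdG,GK}. The sections used in Step 4 are Pl\"ucker coordinates, as in the construction of Hasse invariants in \cite{GK}.
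\end{Rem}

\subsection{Organization of the paper}
Section \ref{Sec:Prelim} states what we need about Shimura varieties and buildings. The function $h$ is constructed in Section \ref{Sec:Heights}. Theorem \ref{Thm:Nef} is proved in Section \ref{Sec:Nef}, and Theorem \ref{Thm:Seshadri} and Corollary \ref{Cor:Abelian} are proved in Section \ref{Sec:Seshadri}.

\subsection{Notation and conventions}
\begin{itemize}[leftmargin=*]
\item From now on, a \emph{curve} is smooth, projective and connected over $k$.
\item Let $T_c$ be the image of $T$ in $G_c$, and put $V_c=X_*(T_c)_\R$. We give $V_c$ the Weyl-invariant inner product for which $(\alpha^\vee,x)=\langle\alpha,x\rangle$ whenever $\alpha$ is long. In simply laced types all roots are long.
\item The affine simple roots are $a_{0_c}=1-\theta_c$, and $a_i=\alpha_i$ for the other nodes. In each factor we have $\sum_i n_ia_i=1$ for positive integers $n_i$. The \emph{standard alcove} is the closed simplex $\{a_i\ge0\}\subset V_c$. Its panel $a_i=0$ and the opposite vertex both have \emph{type} $i$.
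\item For a perfect $k$-algebra $R$ we write $L^+\cG(R)=\cG(W(R))$ and $L\cG(R)=\cG(W(R)[1/p])$.
\end{itemize}

\section{Preliminaries}\label{Sec:Prelim}

\subsection{Crystals on Shimura varieties}

\subsubsection{} By a \emph{crystal} on a perfect $k$-scheme we mean an $L^+\cG$-torsor $\cE$ together with an isomorphism $\varphi\colon\sigma^*L\cE\to L\cE$, where $L\cE$ is the induced $L\cG$-torsor. The pair $(L\cE,\varphi)$ is its \emph{isocrystal}. A \emph{lattice} is a reduction of $L\cE$ to $L^+\cG$. The rule $\Phi(\cE')=\varphi(\sigma^*\cE')$ permutes the lattices.

\begin{Thm}\label{Thm:Input}
The following statements hold.
\begin{enumerate}[$(i)$]
\item There is a crystal $\cE$ on $S^{\perf}$ whose reduction modulo $p$ is $\cH$. At geometric points, $\Phi^{-1}\cE$ and $\Phi\cE$ are modifications of $\cE$ of constant minuscule type. The corresponding parabolic reductions of $\cH$ are the Hodge filtration and the conjugate filtration, respectively.
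\item For $s\in S(k)$, let $X_s$ be the affine Deligne--Lusztig variety of lattices $\cE'$ in the isocrystal of $s$ such that $(\cE',\Phi^{-1}\cE')$ has the relative position occurring in $(i)$. There is a morphism $X_s\to S^{\perf}$ along which $\cE$ pulls back to the universal lattice, compatibly with $\varphi$.
\item There is a point $s\in S(k)$ whose isocrystal is basic.
\end{enumerate}
\end{Thm}

For $(i)$ and $(ii)$ see \cite[Section 7.2]{XZ}, which builds on \cite[Proposition 1.4.4]{KisII}. Part $(ii)$ also follows from the fiber product formula \cite[Theorem VII]{DHKZ}. The structure modulo $p$ is defined on $S$ itself, where it is the $G$-zip of \cite{Zha}. Part $(iii)$ is a case of \cite[Theorem 1]{KMS}.

\begin{Lem}\label{Lem:Basic}
If $\chi\in X^*(G)$, then $\cL(\chi)$ has degree zero on every curve mapping to $Y$. If $S$ is proper, then $\cL(\lambda_0)$ is ample for some $\lambda_0$.
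\end{Lem}

\begin{proof}
Push $\cE$ out along $\chi$ and rescale $\varphi$ by a power of $p$. This gives $\cL(\chi)^{p}\simeq\cL(\sigma\chi)$ on $Y^{\perf}$. The first claim follows because $\sigma$ has finite order on $X^*(G)$.

The Hodge line bundle comes from a character of $P$, and it is ample on $S$. For $\lambda_0$ we take a regular dominant weight plus a large multiple of this character.
\end{proof}

\subsection{Buildings}

\subsubsection{} Let $\cE$ be a crystal over an algebraically closed field $F\supset k$. The automorphism group of $L\cE$ is a split reductive group over $W(F)[1/p]$. Let $\cB_c$ be the Bruhat--Tits building of its adjoint factor $c$, metrized using $V_c$. The lattice $\cE$ gives a vertex $\Lambda_c\in\cB_c$ of type $0_c$. Frobenius induces simplicial isometries $\Phi\colon\cB_c\to\cB_{\sigma c}$.

We use the following standard facts. The building is contractible, and any two simplices lie in a common apartment. Any two alcoves containing a given simplex are joined by a gallery whose panels contain that simplex. The alcoves containing $\Lambda_c$ are the Borel reductions of the factor $c$ of $\cE$ modulo $p$, and the edges at $\Lambda_c$ are its maximal parabolic reductions.

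A \emph{chart} at an alcove $\fa$ is a type-preserving identification of an apartment containing $\fa$ with $V_c$, under which $\fa$ is the standard alcove.

\subsubsection{}\label{subsub:FlagAlcove} Suppose that $\cE$ comes from a point of $Y(F)$. The Borel reduction gives alcoves $\fa_c\ni\Lambda_c$. Write $\fa=(\fa_c)_c$, and for $i\in\widetilde\Delta$ let $v_i$ be the vertex of $\fa$ of type $i$.

The Borel reduction refines the Hodge filtration. So Theorem \ref{Thm:Input}$(i)$ shows that $\Phi^{-1}\Lambda_{\sigma c}$ equals $v_{\eta_c}$ for noncompact $c$, and equals $\Lambda_c$ for compact $c$. On types, $\Phi$ acts by $\sigma$ composed with an element of $\pi_1(G^{\ad})$. Comparing with \eqref{eq:gamma}, we find that it acts by $\gamma$, and that
\begin{equation}\label{eq:Hodge}
\Phi\big(v_{\gamma^{-1}(0_c)}\big)=v_{0_c}\qquad\text{for every factor }c.
\end{equation}

\section{Heights on buildings}\label{Sec:Heights}

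Throughout this section $C$ is a curve with function field $K$, and $\cE$ is any crystal on $C^{\perf}$. We form the buildings $\cB_c$ over an algebraic closure $\overline K$. The result of the section is Theorem \ref{Thm:Height}, which constructs a nonnegative convex function on each of them.

\subsection{The degree of an alcove}

\subsubsection{} A finite extension $K'\subset\overline K$ of $K$ defines a cover $C'\to C$. We have $\operatorname{Pic}(C'^{\perf})=\operatorname{Pic}(C')[1/p]$, so line bundles on $C'^{\perf}$ have degrees. We divide all degrees and intersection numbers by $[K':K]$, which makes them independent of $K'$.

Let $\mathcal I_c$ be the Iwahori subgroup of the loop group of the factor $c$ given by the inverse image of the Borel subgroup. The Witt vector affine flag variety is an increasing union of perfections of projective varieties, see \cite{Zhu} and \cite[Section 9]{BS}. An alcove $\fa\subset\cB_c$ is a $\overline K$-point of the twist by $\cE$ of its neutral component. By the valuative criterion, this point extends uniquely to a section over $C'^{\perf}$ for all large $K'$.

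The section is an $\mathcal I_c$-torsor, and it induces a $T_c$-torsor. Let $\cL_\fa(\chi)$ be the line bundle attached to a character $\chi$ of $T_c$. We define $\nu(\fa)\in V_c$ by
\[
\langle\chi,\nu(\fa)\rangle=\deg\cL_\fa(\chi).
\]

\subsubsection{}\label{subsub:Ruled} Let $i$ be a node of the factor $c$. The parahoric group of the panel of type $i$ has a reductive quotient $H_i$ with roots $\pm\alpha_i$. The image of $\mathcal I_c$ in $H_i$ is the Borel subgroup with root $-\alpha_i$.

Thus the panel of $\fa$ of type $i$ determines an $H_i$-torsor on $C'^{\perf}$, and hence a $\PP^1$-bundle. The alcove $\fa$ determines a section $s_\fa$ of this bundle with normal bundle $\cL_\fa(\alpha_i)$. After enlarging $K'$, the bundle and its section descend to $C'$, and we obtain
\begin{equation}\label{eq:SelfInt}
s_\fa^2=\langle\alpha_i,\nu(\fa)\rangle .
\end{equation}
The bundle and its section depend only on the panel and the alcove. In particular, they are the same if we use a different component of the affine flag variety.

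If $\fa'\ne\fa$ is another alcove containing the same panel, we put $e(\fa,\fa')=s_\fa\cdot s_{\fa'}$. This number is nonnegative because the two sections are distinct.

\begin{Lem}\label{Lem:Degrees}
Let $\fa\subset\cB_c$ be an alcove.
\begin{enumerate}[$(i)$]
\item Suppose that $\fa'\ne\fa$ shares the panel of type $i$ with $\fa$, and let $r_i$ be the linear reflection in $\alpha_i$. Then $\nu(\fa)-r_i\nu(\fa')=e(\fa,\fa')\,\alpha_i^\vee$.
\item If $\Phi$ sends the type $i$ to the type $i'$, then $\langle\alpha_{i'},\nu(\Phi\fa)\rangle=p\langle\alpha_i,\nu(\fa)\rangle$.
\item There is a constant $M\ge0$ such that $(\nu(\fa),x)\ge-M\lVert x\rVert$ for all alcoves $\fa$ containing $\Lambda_c$ and all dominant $x\in V_c$.
\end{enumerate}
\end{Lem}

\begin{proof}
A character $\chi$ with $\langle\chi,\alpha_i^\vee\rangle=0$ extends to $H_i$, so $\cL_\fa(\chi)\simeq\cL_{\fa'}(\chi)$. Hence the left side of $(i)$ is a multiple of $\alpha_i^\vee$. By \eqref{eq:SelfInt}, its pairing with $\alpha_i$ is $s_\fa^2+s_{\fa'}^2$. The difference of two sections of a ruled surface is numerically a multiple of a fiber, so it has square zero. Thus $s_\fa^2+s_{\fa'}^2=2e(\fa,\fa')$, which proves $(i)$.

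The $\PP^1$-bundle with section attached to $(\Phi\fa,i')$ is the pullback under absolute Frobenius of the one attached to $(\fa,i)$. So $(ii)$ follows from \eqref{eq:SelfInt}.

For $(iii)$, let $\chi$ be a dominant character of $T_c$, and let $\mathcal V$ be the vector bundle on $C^{\perf}$ associated with the representation $H^0(G/B,\cL(\chi))$. Choose a line bundle $\mathcal A$ such that $\mathcal V\otimes\mathcal A$ is globally generated. If $\fa$ contains $\Lambda_c$, then $\cL_\fa(\chi)$ is a quotient of the pullback of $\mathcal V$. Therefore $\langle\chi,\nu(\fa)\rangle\ge-\deg\mathcal A$. Applying this to multiples of the fundamental weights proves $(iii)$.
\end{proof}

\subsection{The height function}

\begin{Thm}\label{Thm:Height}
There is a unique function $h\colon\coprod_c\cB_c\to\R$ such that
\begin{enumerate}[$(i)$]
\item on each alcove $\fa$ it is affine, with gradient $\nu(\fa)$ in a chart at $\fa$, and
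\item $h\circ\Phi=ph$.
\end{enumerate}
It is convex on every apartment, and $h\ge0$.
\end{Thm}

\begin{proof}
Fix $x\in\cB_c$. On each alcove $\fa$ containing $x$, take the affine function with gradient $\nu(\fa)$ that vanishes at $x$. Suppose that two such alcoves $\fa\neq\fa'$ share a panel of type $i$. In a chart at $\fa$ that contains $\fa'$, the two gradients are $\nu(\fa)$ and $r_i\nu(\fa')$. By Lemma \ref{Lem:Degrees}$(i)$ their difference is orthogonal to the panel, so the two functions agree on the panel. Using galleries, we see that any two of our functions agree wherever both are defined.

So functions satisfying $(i)$ exist locally, and they are locally unique up to constants. Since $\cB_c$ is contractible, there is such a function $h_c$ on all of $\cB_c$, unique up to a constant. By Lemma \ref{Lem:Degrees}$(ii)$, the function $h_{\sigma c}\circ\Phi-ph_c$ is constant. The linear map $(t_c)_c\mapsto(t_{\sigma c}-pt_c)_c$ is bijective, so exactly one choice of constants gives $(ii)$.

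In an apartment, consider a line that avoids the simplices of codimension two and is not contained in a wall. By Lemma \ref{Lem:Degrees}$(i)$, the slope of $h$ along this line does not decrease when the line crosses a wall. Such lines are dense, so $h$ is convex on the apartment.

Now let $y\in\cB_c$. The segment from $\Lambda_c$ to $y$ starts inside an alcove containing $\Lambda_c$, and its direction is dominant in a chart at that alcove. Convexity and Lemma \ref{Lem:Degrees}$(iii)$ give
\[
h(y)\ge h(\Lambda_c)-M\,d(\Lambda_c,y).
\]
Choose $f\ge1$ with $\sigma^fc=c$, and take $y=\Phi^{fN}x$ for $x\in\cB_c$ and $N\ge1$. Since $\Phi$ is an isometry, we get
\[
p^{fN}h(x)\ge h(\Lambda_c)-M\big(d(\Lambda_c,x)+N\,d(x,\Phi^fx)\big).
\]
Dividing by $p^{fN}$ and letting $N\to\infty$ shows that $h(x)\ge0$.
\end{proof}

\subsubsection{} In a chart at $\fa$, we write $h_\fa$ for the affine function on $V_c$ that agrees with $h$ on $\fa$. Suppose that $\fa'$ is the neighbor of $\fa$ across the panel of type $i$, and that $\alpha_i$ is long. Then Lemma \ref{Lem:Degrees}$(i)$ says that
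\begin{equation}\label{eq:Jump}
h=h_\fa-e(\fa,\fa')\,a_i\qquad\text{on }\fa'.
\end{equation}

\begin{Lem}\label{Lem:Constant}
Suppose that the isocrystal of $\cE$ is pulled back from $k$. Then $h$ vanishes at every vertex defined over $k$.
\end{Lem}

\begin{proof}
Alcoves defined over $k$ have $\nu=0$. So $h$ takes a constant value $t_c$ on the building over $k$ of the factor $c$. These buildings are permuted by $\Phi$, so $t_{\sigma c}=pt_c$ for all $c$. This forces $t_c=0$.
\end{proof}

\section{The nef cone}\label{Sec:Nef}

We prove Theorem \ref{Thm:Nef} in this section. Section \ref{sub:Lower} bounds degrees from below, and Section \ref{sub:Curves} constructs curves that attain the bound.

\subsection{A lower bound for degrees}\label{sub:Lower}

\subsubsection{} Let $C\to Y$ be a morphism from a curve, and apply Section \ref{Sec:Heights} to the pullback of $\cE$. Let $\fa$ and $v_i$ be as in Section \ref{subsub:FlagAlcove}. On $\fa_c$ we have $h=\sum_i n_ih(v_i)a_i$, where $i$ runs over the nodes of $c$. Taking gradients gives
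\begin{equation}\label{eq:Gradient}
\nu(\fa_c)=\sum_i d_i\,h(v_i)\,\alpha_i^\vee,\qquad d_i=\frac{2n_i}{(\alpha_i^\vee,\alpha_i^\vee)}>0 .
\end{equation}
Every node of a chain is the image of an extra node under a diagram automorphism, so it has $d_i=1$.

Write $\lambda$ as the sum of a rational combination of roots and an element of $X^*(G)_\Q$. By Lemma \ref{Lem:Basic} and \eqref{eq:Gradient},
\begin{equation}\label{eq:Degree}
\deg_C\cL(\lambda)=\sum_{i\in\widetilde\Delta}d_i\,h(v_i)\,\langle\lambda,\alpha_i^\vee\rangle .
\end{equation}

\begin{Lem}\label{Lem:Exceptional}
Let $c$ be exceptional. Then $h(v_{\gamma^{-j}(0_c)})\ge p^{-j}h(\Lambda_c)$ for $0\le j\le\ell_c$.
\end{Lem}

\begin{proof}
Let $f$ be the size of the $\sigma$-orbit of $c$. Put $q=p^f$, $\Psi=\Phi^f$, $\Lambda=\Lambda_c$ and $x=\Psi^{-1}\Lambda$. By \eqref{eq:Hodge} we have $x=v_{\eta_c}$, and $h(x)=h(\Lambda)/q$. Represent the vertices of $\cB_c$ by lattices in an $n$-dimensional vector space. After dualizing if necessary, we may assume that $x\subset\Lambda$ has colength one.

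For $0\le b<n$, let $m_b\ge0$ be the infimum of $h(v)$ over the lattices $p\Lambda\subset v\subset\Lambda$ of colength $b$ in $\Lambda$. Write $j=bf+r$ with $0\le r<f$. By \eqref{eq:Hodge}, the map $\Phi^r$ sends $\Lambda_{\sigma^{-r}c}$ to $\Lambda$. It therefore sends $v_{\gamma^{-j}(0_c)}$ to one of the lattices of colength $b$. So it suffices to show that $m_b\ge q^{-b}h(\Lambda)$, for $b\le1$ in the unitary case and for $b<n$ in the split case. This is clear for $b=0$.

Let $v$ be a lattice as above with $v\not\subset x$, so that $v+x=\Lambda$. The lattices $\Lambda$, $v$, $x$ and $v\cap x$ lie in one apartment, where the segments $[v,x]$ and $[\Lambda,v\cap x]$ have the same midpoint. Since $v\cap x\supset p\Lambda$, the second segment is an edge or a point, so $h$ is affine on it. Convexity gives
\begin{equation}\label{eq:Submodular}
h(v)+h(x)\ge h(\Lambda)+h(v\cap x).
\end{equation}
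For $b=1$ we conclude that either $v=x$ or $h(v)\ge(1-1/q)h(\Lambda)$. In both cases $h(v)\ge h(\Lambda)/q$. This settles the unitary case.

In the split case, $\Psi$ comes from a semilinear automorphism of the vector space, which we scale so that $\Psi x=\Lambda$. Let $v$ have colength $b\ge1$. If $v\subset x$, then $\Psi v$ has colength $b-1$ in $\Lambda$ and contains $p\Lambda$, so $h(v)\ge m_{b-1}/q$. Otherwise $\Psi(v\cap x)$ has colength $b$ in $\Lambda$ and contains $p\Lambda$, so \eqref{eq:Submodular} gives
\[
h(v)\ge m_b/q+(1-1/q)h(\Lambda).
\]
Taking the infimum over $v$, we find that $m_b\ge m_{b-1}/q$ or $m_b\ge h(\Lambda)$. Induction on $b$ finishes the proof.
\end{proof}

\begin{Prop}\label{Prop:Lower}
If $\lambda$ satisfies condition $(a)$ of Theorem \ref{Thm:Nef}, then
\[
\deg_C\cL(\lambda)\ge\sum_{c\ \mathrm{noncompact}}I_c(\lambda)\,h(\Lambda_c).
\]
\end{Prop}

\begin{proof}
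The chains are pairwise disjoint. Define $h'_i=p^{-j}h(\Lambda_c)$ if $i=\gamma^{-j}(0_c)$ lies in the chain of $c$, and $h_i'=0$ if $i$ lies in no chain. Replacing each $h(v_i)$ by $h_i'$ in \eqref{eq:Degree} gives the right side of the proposition.

Suppose that $i$ is an extra node or a node $\eta_c$. If the $\sigma$-orbit of its factor contains a noncompact factor, then $i$ lies in a chain, and repeated use of \eqref{eq:Hodge} gives $h(v_i)=h_i'$. If it does not, then \eqref{eq:Hodge} shows that a power of $\Phi$ fixes $v_i$, so $h(v_i)=0=h_i'$.

Every other node $i$ is the node of a compact simple root, so $\langle\lambda,\alpha_i^\vee\rangle\ge0$. It lies either in no chain or in the chain of an exceptional factor. Hence $h(v_i)\ge h_i'$, by Theorem \ref{Thm:Height} or by Lemma \ref{Lem:Exceptional}.
\end{proof}

\subsection{Extremal curves}\label{sub:Curves}

\subsubsection{}\label{subsub:Families} Fix a basic point $s\in S(k)$. Its isocrystal is represented by the length zero element of the extended affine Weyl group that lies in the relevant minuscule double coset. Hence there is a lattice $\cE_0\in X_s(k)$ whose vertices lie in a $\Phi$-stable tuple of alcoves $\fa_0$ defined over $k$. We label types using $\cE_0$.

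Let $J\subset\widetilde\Delta$ be a subset containing no connected component of the diagram. The tuples of alcoves that have the same vertices as $\fa_0$ outside $J$ are parametrized by the perfection of a flag variety $\mathcal F_J$. They are the tuples $g\fa_0$, with $g$ in the parahoric group of type $J$.

Suppose that $C$ is a curve in $\mathcal F_J$ along which \eqref{eq:Hodge} holds. Then the lattices $g\cE_0$ define a morphism $C^{\perf}\to X_s$. Indeed, a relative position is determined by its images for $G^{\ad}$ and in $\pi_1(G)$. The first is correct by \eqref{eq:Hodge}, and the second does not depend on $g$.

By \eqref{eq:Hodge} again, the alcoves refine the Hodge filtration. Theorem \ref{Thm:Input}$(ii)$ therefore gives a morphism $C^{\perf}\to Y^{\perf}$. After replacing $C$ by a purely inseparable cover, it comes from a morphism $C\to Y$. The isocrystal on this curve is constant. Its vertices outside $J$ are defined over $k$, so they have height zero by Lemma \ref{Lem:Constant}. Finally, some $\nu(\fa_c)$ is nonzero, because an ample homogeneous line bundle on $\mathcal F_J$ has positive degree on $C$.

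\begin{Prop}\label{Prop:Curves}
Let $c$ be noncompact. If $c$ is split exceptional, assume that $S$ is proper. Then there is a curve $C_c\to Y$ with $h(\Lambda_c)>0$, such that $h(v_{\gamma^{-j}(0_c)})=p^{-j}h(\Lambda_c)$ for $0\le j\le\ell_c$, and $h(v_i)=0$ for $i$ outside the chain of $c$. In particular,
\[
\deg_{C_c}\cL(\lambda)=I_c(\lambda)\,h(\Lambda_c)\qquad\text{for all }\lambda .
\]
\end{Prop}

\begin{proof}
The last formula follows from the other assertions by \eqref{eq:Degree}. Let $J$ be the chain of $c$, and write $i_j=\gamma^{-j}(0_c)$ and $\ell=\ell_c$.

\emph{Suppose first that $c$ is not exceptional.} No two nodes of $J$ are joined by an edge. Hence $\mathcal F_J=\prod_{j=0}^{\ell}\PP^1_j$, where $\PP^1_j$ parametrizes the vertex of type $i_j$. Since $\fa_0$ is $\Phi$-stable, $\Phi$ maps $\PP^1_j$ to $\PP^1_{j-1}$ by a Frobenius morphism for $j\ge1$. Consider the curve
\[
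\PP^1_\ell\to\mathcal F_J,\qquad z\mapsto(\Phi^{\ell-j}z)_{0\le j\le\ell}.
\]
We check \eqref{eq:Hodge} for each extra node $0_{c'}$. If $0_{c'}\in J$, then $0_{c'}=i_j$ with $j<\ell$, and the relation holds by construction. If $0_{c'}\notin J$, then $\gamma^{-1}(0_{c'})\notin J$ as well, because $\gamma(0_c)$ is not an extra node. In that case both vertices belong to $\fa_0$, and the relation holds again.

Section \ref{subsub:Families} now gives a curve $C_c\to Y$ whose heights vanish outside $J$. On $J$ they are as claimed, since $h\circ\Phi=ph$. They do not all vanish, by \eqref{eq:Gradient}, so $h(\Lambda_c)>0$.

\emph{Suppose now that $c$ is exceptional.} Then $J$ is a $\gamma$-orbit, and $i^*=\gamma(0_c)$ is the node of a simple root. We look for a curve along which $\fa$ and $\Phi\fa$ have the same vertices, except perhaps for the vertex of type $i^*$. In other words, we require
\begin{equation}\label{eq:Break}
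\Phi(v_i)=v_{\gamma(i)}\qquad\text{for all }i\ne0_c .
\end{equation}
This relation gives the claimed heights on $J$, and it forces the heights on all other $\gamma$-orbits to vanish. So it is enough to find a curve that satisfies \eqref{eq:Break} and on which $\nu\neq0$.

In the unitary case, $J$ contains no connected component, and $\Phi$ is a Frobenius endomorphism of $\mathcal F_J$. Condition \eqref{eq:Break} defines the closure of the Deligne--Lusztig variety of a simple reflection. This is smooth and projective of dimension one \cite{DL}. Since \eqref{eq:Break} implies \eqref{eq:Hodge}, we may apply Section \ref{subsub:Families} to one of its components.

In the split case we work on $Y$ itself. By \eqref{eq:Hodge}, both $\fa$ and $\Phi\fa$ contain all the vertices $\Lambda_{c'}$. So they define two Borel reductions of $\cH$ over $Y^{\perf}$. These descend to a Frobenius twist of $Y$, which has the same underlying space as $Y$. Trivializing the first reduction \'etale locally turns the second into a morphism to $G/B$.

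Condition \eqref{eq:Break} defines a closed subset $Z\subset Y$, which is locally the preimage of the Schubert line of $i^*$. That line is smooth, so $Z$ is locally cut out by $\dim G/B-1$ equations. On the other hand,
\[
\dim Y=\dim G/P+\dim P/B=\dim G/B,
\]
and $Z$ contains the point given by $(\cE_0,\fa_0)$. Thus $\dim Z\ge1$. As $Y$ is proper, there is a nonconstant morphism from a curve to $Z$. On this curve $\nu\ne0$, because the ample class $\cL(\lambda_0)$ has positive degree.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{Thm:Nef}]
If $(a)$ and $(b)$ hold, then $\cL(\lambda)$ has nonnegative degree on every curve, by Proposition \ref{Prop:Lower} and the inequality $h\ge0$.

Conversely, for each compact simple root $\alpha$, the fibers $P/B$ of $Y\to S$ contain a line on which $\cL(\lambda)$ has degree $\langle\lambda,\alpha^\vee\rangle$. On the curve $C_c$, its degree is a positive multiple of $I_c(\lambda)$. So nefness implies $(a)$ and $(b)$, and ampleness implies the strict inequalities.

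Finally, suppose that $S$ is proper and that the inequalities are strict. Then $\cL(\lambda-\epsilon\lambda_0)$ is nef for small rational $\epsilon>0$. Hence $\cL(\lambda)$ is ample.
\end{proof}

\section{Seshadri constants}\label{Sec:Seshadri}

In this section we keep the assumptions of Section \ref{sub:IntroSeshadri}. They exclude the split exceptional case. We write $\Lambda=\Lambda_c$, $\eta=\eta_c$ and $\Psi=\Phi^f$.

\subsection{The superspecial locus}\label{sub:Superspecial}
Let $\cH_{c'}$ be the $G_{c'}$-torsor induced by $\cH$. The Hodge filtration is a section $x$ of the bundle $\cH_c/P_c\to S$. The conjugate filtration is a parabolic reduction of $\cH_{\sigma c}$. For compact $c'$, Frobenius gives an isomorphism $\sigma^*\cH_{c'}\simeq\cH_{\sigma c'}$. Applying $f-1$ of these isomorphisms to the conjugate filtration gives a parabolic reduction $y$ of $\cH_c$.

At a geometric point, $x$ and $y$ correspond to the neighbors $\Psi^{-1}\Lambda$ and $\Psi\Lambda$ of $\Lambda$. Both have type $\eta$ by our assumption on $\gamma^f$. So $y$ is also a section of $\cH_c/P_c$, and we define $\Sigma\subset S$ to be the closed subscheme where $x=y$.

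The section $y$ is horizontal for the Gauss--Manin connection. The covariant derivative of $x$ is the Kodaira--Spencer map, which is an isomorphism by the description of the complete local rings in \cite{KisI}. So the two sections meet transversally, and $\Sigma$ is finite and reduced.

\subsection{A Liouville inequality}
Let $C\to S$ be a morphism from a curve whose image is not contained in $\Sigma$. Let $m(C)$ be the degree of the pullback of $\Sigma$ to $C$. We also write $x$ and $y$ for the vertices $\Psi^{-1}\Lambda$ and $\Psi\Lambda$ over the geometric generic point of $C$. They are distinct. Putting $u=h(x)$, we have
\[
h(\Lambda)=qu,\qquad h(y)=q^2u .
\]

\begin{Prop}\label{Prop:Liouville}
We have $m(C)\le\kappa u$. The curve $C_c$ of Proposition \ref{Prop:Curves} does not map into $\Sigma$, and for it equality holds.
\end{Prop}

\begin{proof}
Choose an apartment containing the edges $[\Lambda,x]$ and $[\Lambda,y]$. Take $\Lambda$ as its origin, and put $z=(x+y)/2$. Every root takes values in $\{0,\pm1\}$ at $x$ and at $y$. So the values of a root at $\Lambda$, $x$ and $z$ lie either all in $[0,1]$ or all in $[-1,0]$. Hence some alcove $\fb$ of the apartment contains these three points. In the chart at $\fb$, the vertex $x$ is the fundamental coweight $\varpi^\vee$ of $\eta$, and $y=w\varpi^\vee$ for an element $w$ of the Weyl group.

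Over a cover of $C$, the alcove $\fb$ is a Borel reduction of $\cH_c$. Relative to this reduction, the section $x$ is the base point of $G_c/P_c$, and $y$ lies generically in the Bruhat cell of $w$. Thus $y$ lies everywhere in the closure of this cell.

On this Schubert variety, the extremal Pl\"ucker coordinate is a section of the line bundle of weight $\varpi$. It is a $B$-eigenvector of weight $w\varpi$, it is invertible on the open cell, and it vanishes at the base point. It therefore defines a nonzero map
\[
\cL_\fb(w\varpi)\to y^*\cL(\varpi)
\]
that vanishes on the subscheme where $x=y$. (If $\varpi$ is not a character of $T_c$, we use a power of this section and divide degrees accordingly.)

Since $\alpha_\eta$ is long, we have $\langle\varpi,\nu\rangle=(\varpi^\vee,\nu)$ for all $\nu\in V_c$. The source of the map therefore has degree $h_\fb(y)-h(\Lambda)$. Computing in an alcove that contains $[\Lambda,y]$, we see that the target has degree $h(y)-h(\Lambda)$. As $x$ and $z$ lie in $\fb$, we have $h_\fb(y)=2h(z)-h(x)$. We obtain
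\[
m(C)\le h(y)-h_\fb(y)=h(x)+h(y)-2h(z).
\]
The inequality $h(z)\ge0$ now gives $m(C)\le(q^2+1)u$.

If $c$ is exceptional, then $x$ and $y$ are distinct lattices of colength one in $\Lambda$. In this case $z$ is also the midpoint of the edge $[\Lambda,x\cap y]$. So $2h(z)=h(\Lambda)+h(x\cap y)\ge qu$, and $m(C)\le(q^2-q+1)u$.

Now take $C=C_c$. Then $u>0$, so $h(x)\ne h(y)$ and $x\ne y$. By construction, the vertices of $\fa_c$ other than $x$ and $\Lambda$ belong to $\fa_0$, and $\Psi$ permutes them. Hence $\Psi\fa_c$ is a neighbor of $\fa_c$ across the panel of type $\eta$, and its remaining vertex is $y$. The $\PP^1$-bundle of this panel embeds in $\cH_c/P_c$, so $m(C)=e(\fa_c,\Psi\fa_c)$.

In a chart at $\fa_c$ containing $\Psi\fa_c$, we have $y=x-\alpha_\eta^\vee$ and $a_\eta(y)=-1$. By \eqref{eq:Gradient} we have $\nu(\fa_c)=u\alpha_\eta^\vee-qu\,\theta_c^\vee$. So \eqref{eq:Jump} gives
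\[
m(C)=h(y)-h(x)+\langle\alpha_\eta,\nu(\fa_c)\rangle=\big(q^2+1-q\langle\alpha_\eta,\theta_c^\vee\rangle\big)u .
\]
The pairing $\langle\alpha_\eta,\theta_c^\vee\rangle$ is $1$ if $c$ is exceptional and $0$ otherwise. Thus $m(C)=\kappa u$.
\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem \ref{Thm:Seshadri}]
Each component of $E$ is isomorphic to $\PP^{\dim S-1}\times P/B$, and $\cL(\lambda)-tE$ restricts to $\mathcal O(t)\boxtimes\cL(\lambda)$. This restriction is nef exactly when $t\ge0$ and $(a)$ holds. We assume both conditions from now on.

Let $C\to\widetilde Y$ be a curve that does not map into $E$. Then $E\cdot C=m(C)$. Propositions \ref{Prop:Lower} and \ref{Prop:Liouville} give
\[
\deg_C\big(\cL(\lambda)-tE\big)\ge\big(qI_c(\lambda)-\kappa t\big)u,
\]
where $u\ge0$. For the lift of $C_c$ this is an equality with $u>0$. This proves the first assertion.

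For the second, note that $\deg_C\omega=h(\Lambda)-h(x)=(q-1)u$. If $C$ is the normalization of a complete integral curve in $S$, then $m(C)$ is the sum of the multiplicities of that curve at the points of $\Sigma$. The ratio $\deg_C\omega/m(C)$ is unchanged by finite covers. By Proposition \ref{Prop:Liouville} it is at least $(q-1)/\kappa$, with equality for the image of $C_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Abelian}]
A finite \'etale cover of the base multiplies both sides by its degree. So we may assume that $A$ comes from a morphism to a Siegel modular variety $S$. Here $q=p$, the unique factor is not exceptional, and $\omega$ has the same degree as the Hodge bundle by Lemma \ref{Lem:Basic}. The Hodge and conjugate filtrations of an abelian variety agree exactly when its $a$-number is $g$, that is, when it is superspecial \cite{Oort}. The corollary follows from Proposition \ref{Prop:Liouville} and the formula $\deg\omega_A=(p-1)u$.
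\end{proof}

\end{document}
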